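# Statistical inference for Wasserstein GANs: a central limit theorem for the empirical Wasserstein distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Wasserstein generative adversarial network (GAN) minimizes the distance $W_1(P_n,Q)$ between the empirical measure of a sample from $P$ and a generated distribution $Q$. For a correct generator, $Q=P$, the limit distribution of this criterion has been unknown for densities in dimension $d\ge2$. We prove that it is normal for all $d\ge5$. The normal approximation holds with a polynomial error bound, uniformly over all $P$ and $Q$ with densities bounded above and below on a convex body or on the flat torus. It therefore covers correct, incorrect and nearly correct generators at once. For the uniform distribution on the torus, $n^{1/2+1/d}\{W_1(P_n,P)-\mathbb EW_1(P_n,P)\}$ has a nondegenerate normal limit. We derive confidence sets for the entire solution set of a correctly specified Wasserstein GAN, with a coverage error that does not depend on the number of parameters. The proofs rest on a deterministic estimate of the effect of one observation on the optimal discriminator.

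**MSC2020 subject classifications:** Primary 60F05, 62G20; secondary 49Q22, 68T07.

## 1 Introduction

A generative adversarial network (GAN; Goodfellow et al., 2014) fits a simulator to data by playing it against an adversary. The simulator, or generator, turns a noise vector $Z$ into a synthetic observation $G(Z,\gamma)$. The adversary, or discriminator, looks for a feature that separates synthetic observations from real ones. In the Wasserstein GAN of Arjovsky et al. (2017), the discriminator ranges over the class $\mathcal D$ of all 1-Lipschitz functions.

Let $X,X_1,\dots,X_n$ be independent $d$-dimensional observations with distribution $P$. The population and sample problems are

$$
\inf_{\gamma\in\Gamma}\ \sup_{D\in\mathcal D}\ \bigl\{\mathbb E[D(X)]-\mathbb E[D(G(Z,\gamma))]\bigr\} \tag{1}
$$

and

$$
\inf_{\gamma\in\Gamma}\ \sup_{D\in\mathcal D}\ \Bigl\{\frac1n\sum_{i=1}^nD(X_i)-\mathbb E[D(G(Z,\gamma))]\Bigr\}. \tag{2}
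$$

Write $Q_\gamma$ for the distribution of $G(Z,\gamma)$ and $P_n$ for the empirical measure. By Kantorovich–Rubinstein duality, the inner suprema are the Wasserstein distances $W_1(P,Q_\gamma)$ and $W_1(P_n,Q_\gamma)$.

For the original GAN, Biau et al. (2020) obtained asymptotic normality when the solution is unique. Meitz (2024) allowed many solutions and proposed confidence sets for the whole solution set, calibrated by the limit distribution of a sample criterion. That analysis keeps the number of parameters fixed and starts from a functional central limit theorem for the objective. It leaves open the Wasserstein GAN, as well as finite-sample results that remain meaningful when parameters outnumber observations.

Problem (2) raises both issues. Its discriminator is infinite-dimensional, and for $d\ge2$ the functional central limit theorem fails. The difficulty is already present at a single generator that reproduces $P$, where the criterion is $W_1(P_n,P)$. For a density in dimension $d\ge3$, this statistic has mean of order $n^{-1/d}$ (Dudley, 1969; Dobrić and Yukich, 1995). Standard concentration inequalities bound its fluctuations by $n^{-1/2}$. To our knowledge, no nondegenerate limit theorem has been proved for it, for any density in any dimension $d\ge2$.

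This paper proves such a theorem for all $d\ge5$. We show that $W_1(P_n,Q)$, standardized by its mean and standard deviation, is within $Cn^{-\beta}$ of a standard normal variable in Kolmogorov distance. The bound is uniform in $P$ and $Q$ and requires no smoothness of their densities. For the uniform distribution on the torus we also identify the exact scale, $n^{-1/2-1/d}$, and prove that the rescaled variance converges.

Two strands of earlier work are closest to ours. The first concerns limit distributions of empirical transport costs. Non-Gaussian limits under $P=Q$ are known on the line (del Barrio et al., 1999), on finite spaces (Sommerfeld and Munk, 2018), and more generally when the dual functions form a Donsker class (Hundrieser et al., 2024). In arbitrary dimension, del Barrio and Loubes (2019) and del Barrio et al. (2024) proved central limit theorems about the mean, at scale $n^{-1/2}$, for strictly convex costs. Their limiting variance is that of the population dual solution, which is constant when $P=Q$. The limit is then degenerate. For $W_1$ there is a further obstacle: when $P=Q$, every discriminator solves the population problem.

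The second strand is the martingale method for geometric functionals (Kesten and Lee, 1996; Penrose and Yukich, 2001). It gives normal limits once the effect of inserting a point is shown to be essentially local. Our main technical contribution is to establish such a property for $W_1$, although inserting one point can alter the transport plan everywhere. We show that the resulting change in the optimal discriminator has the integrability of a Green function, for *every* configuration of the other points (Lemma 1 in Appendix A).

The scope of the results should be kept in mind. They concern full-dimensional distributions and the unrestricted Lipschitz discriminator. The expectation over $Z$ in (2) is evaluated exactly, or with many more draws than there are observations. Dimensions two to four are not covered.

Section 2 states the assumptions, Section 3 gives the limit theorems, Section 4 constructs confidence sets, and Section 5 concludes. The proofs are in Appendices A–C.

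## 2 The Wasserstein GAN minimax problem

The sample space $\mathcal X$ is either a compact convex subset of $\mathbb R^d$ with nonempty interior, or the flat torus $\mathbb R^d/\mathbb Z^d$. In both cases $|x-y|$ denotes the distance between two points. For $\lambda\ge1$, let $\mathcal P$ be the set of probability measures on $\mathcal X$ whose Lebesgue density takes values in $[1/\lambda,\lambda]$.

**Assumption WGAN.**

(a) The dimension satisfies $d\ge5$.

(b) The observations $X_1,\dots,X_n$ are independent with distribution $P\in\mathcal P$.

(c) $Q_\gamma\in\mathcal P$ for every $\gamma\in\Gamma$.

Nothing is assumed about $\Gamma$ or about the map $\gamma\mapsto Q_\gamma$. In particular, $\Gamma$ may be infinite-dimensional and may change with $n$. Throughout, $c$, $C$ and $n_0$ denote positive constants that depend only on $d$, $\mathcal X$ and $\lambda$.

The population and sample max-functions are

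$$
\varphi(\gamma)=W_1(P,Q_\gamma),\qquad \hat\varphi_n(\gamma)=W_1(P_n,Q_\gamma).
$$

Let $\Gamma_0$ be the set of minimizers of $\varphi$, and let $\hat V_n=\inf_\gamma\hat\varphi_n(\gamma)$. The model is *correctly specified* if $P=Q_\gamma$ for some $\gamma$. In that case $\Gamma_0=\{\gamma:Q_\gamma=P\}$, and the solution set of (1) is $\Gamma_0\times\mathcal D$.

For $P,Q\in\mathcal P$, put

$$
e_n(P,Q)=\mathbb E[W_1(P_n,Q)],\qquad s_n^2(P,Q)=\operatorname{Var}[W_1(P_n,Q)].
$$

The discriminator attaining $W_1(P_n,Q)$ is unique once it is normalized to have $Q$-mean zero (see Appendix A). We denote it by $\hat D_n$ and write $\bar D_n(x)=\mathbb E[\hat D_n(x)]$.

## 3 Asymptotic normality

Our main result is the following. Here $\Phi$ is the standard normal distribution function.

**Theorem 1.** *Let $d\ge5$. There is a $\beta>0$, depending only on $d$, such that the following statements hold.*

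*(a) For all $n\ge n_0$ and $P,Q\in\mathcal P$,*

$$
c\ \le\ \frac{s_n^2(P,Q)}{n^{-1-2/d}+n^{-1}\operatorname{Var}[\bar D_n(X)]}\ \le\ C .
$$

*(b) For all $n\ge n_0$ and $P,Q\in\mathcal P$,*

$$
\sup_{x\in\mathbb R}\ \Bigl|\,\mathbb P\Bigl[\frac{W_1(P_n,Q)-e_n(P,Q)}{s_n(P,Q)}\le x\Bigr]-\Phi(x)\Bigr|\ \le\ Cn^{-\beta}.
$$

*(c) Fix $J\ge1$. Let $(N_1,\dots,N_J)$ be a Gaussian vector with the same mean and covariance as $(W_1(P_n,Q_j))_{j\le J}$. Then, as $n\to\infty$,*

$$
\mathbb P[\,W_1(P_n,Q_j)>x_j\text{ for all }j\,]-\mathbb P[\,N_j>x_j\text{ for all }j\,]\to0,
$$

*uniformly over $x\in\mathbb R^J$ and $P,Q_1,\dots,Q_J\in\mathcal P$.*

Part (a) separates two sources of variability. The term $n^{-1}\operatorname{Var}[\bar D_n(X)]$ is the variance of a sample mean, and corresponds to the variance in del Barrio and Loubes (2019). The term $n^{-1-2/d}$ comes from the local arrangement of the observations and is always present. Part (b) holds whichever term dominates, so $Q$ may equal $P$ or approach it at any speed.

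By part (c), if the generator class contains at most $J$ distinct distributions, then the Kolmogorov distance between $\hat V_n$ and $\min_jN_j$ tends to zero. This allows misspecification, ties and near ties.

The centering at $e_n(P,Q)$ cannot in general be replaced by $W_1(P,Q)$, because the bias at $P=Q$ has order $n^{-1/d}$. Nor can another estimator of the distance improve on this order in the worst case by more than logarithmic factors (Liang, 2019; Niles-Weed and Rigollet, 2022; see also Manole and Niles-Weed, 2024).

In the translation-invariant case, the scale can be determined exactly.

**Theorem 2.** *Let $d\ge5$ and let $P$ be the uniform distribution on $\mathbb R^d/\mathbb Z^d$. There is a constant $\sigma_d^2\in(0,\infty)$ such that $n^{1+2/d}s_n^2(P,P)\to\sigma_d^2$ and*

$$
n^{1/2+1/d}\bigl\{W_1(P_n,P)-\mathbb E[W_1(P_n,P)]\bigr\}\ \xrightarrow{\ d\ }\ N(0,\sigma_d^2).
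$$

We outline the argument. Moving one observation changes $\hat D_n$ by at most $Cn^{-1/d-1/q}$ in $L^q$, for a suitable $q>d/(d-2)$. This is the behavior of the Green function $|x|^{2-d}$. We need $q<2$, which is possible exactly when $d\ge5$. Next, the cost of inserting an observation is approximated by a local Lipschitz function of the data and the discriminator. These two facts imply that the conditional variances in the martingale decomposition of $W_1(P_n,Q)$ concentrate. Finally, small clusters of observations supply the lower bound on the variance.

Several ingredients come from earlier work. Kitagawa et al. (2019) treated the Hessian of the semidiscrete dual problem as a graph Laplacian and bounded its spectral gap by a Cheeger inequality. Entropic smoothing of this problem is used in Delalande (2022), and related stability estimates for the quadratic cost are in Delalande and Mérigot (2023). The level-set argument is that of Stampacchia (1965). The uniqueness argument behind Theorem 2 is in the spirit of Huesmann and Sturm (2013). The new step is inequality (5) below, which has the correct order at every scale and needs no information about the shapes of the transport cells.

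## 4 Confidence sets

The numbers $e_n(Q_\gamma,Q_\gamma)$ and $s_n(Q_\gamma,Q_\gamma)$ do not involve $P$. They can be computed to any accuracy by simulating from the generator. Let $z_{1-\alpha}=\Phi^{-1}(1-\alpha)$.

**Procedure 1.** *Set $c_{n,1-\alpha}(\gamma)=e_n(Q_\gamma,Q_\gamma)+z_{1-\alpha}\,s_n(Q_\gamma,Q_\gamma)$ and*

$$
\widehat{\mathrm{CS}}_{n,1-\alpha}=\{\gamma\in\Gamma:\hat\varphi_n(\gamma)\le c_{n,1-\alpha}(\gamma)\}.
$$

**Theorem 3.** *Suppose that Assumption WGAN holds and the model is correctly specified. Let $n\ge n_0$ and $\alpha\in(0,1)$.*

*(a) The coverage probability satisfies*

$$
\bigl|\mathbb P[\Gamma_0\subseteq\widehat{\mathrm{CS}}_{n,1-\alpha}]-(1-\alpha)\bigr|\le Cn^{-\beta}.
$$

*(b) For every $\gamma\in\Gamma$,*

$$
\Bigl|\mathbb P[\gamma\in\widehat{\mathrm{CS}}_{n,1-\alpha}]-\Phi\Bigl(\frac{c_{n,1-\alpha}(\gamma)-e_n(P,Q_\gamma)}{s_n(P,Q_\gamma)}\Bigr)\Bigr|\le Cn^{-\beta}.
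$$

*(c) Every $\gamma\in\widehat{\mathrm{CS}}_{n,1-\alpha}$ satisfies $W_1(P,Q_\gamma)\le W_1(P_n,P)+C(1+|z_{1-\alpha}|)n^{-1/d}$.*

The constants do not depend on $\Gamma$. There may thus be infinitely many solutions and more parameters than observations. Unlike the setting of Meitz (2024), however, coverage here requires correct specification.

Coverage alone could also be obtained by simulating the whole null distribution, as in the Wasserstein goodness-of-fit tests of Hallin et al. (2021). Theorem 3 shows that two moments suffice, and part (b) gives the power of the test uniformly over alternatives.

If $Q$ is replaced by the empirical measure of $m$ draws, the criterion changes by $O_p(m^{-1/d})$. By Theorem 1(a), the normal limits persist whenever $m/n^{1+d/2}\to\infty$.

## 5 Conclusion

We have shown that the Wasserstein GAN criterion is asymptotically normal in dimension five and higher, including at a correct generator. The approximation is uniform and comes with a finite-sample error bound.

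Several questions remain open. We have not treated $d=2,3,4$, or the two-sample problem with equally many real and synthetic observations. When $P=Q$, we have determined the order of the variance explicitly only for the uniform distribution on the torus. The exponent $\beta$ produced by the proof is small. Finally, we do not obtain the limit distribution of the minimizers of (2), or of $\hat V_n$ over a continuum of generated distributions.

## Appendix A: The effect of one observation

In the appendices $d\ge5$, $n\ge n_0$ and $q=7/4$, so that $d/(d-2)<q<2$.

Multiply all distances by $n^{1/d}$. Write $\Omega$ for the dilated space, and keep the names $P$ and $Q$ for the dilated measures. Their densities now lie between $c/n$ and $C/n$. A ball $B(y,s)$ in $\Omega$ has volume at most $Cs^d$, and at least $cs^d$ if $s\le1$. The norms $\|\cdot\|_r$ refer to Lebesgue measure, and $\langle g,\nu\rangle=\int g\,d\nu$.

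Let $\mathcal D_Q$ be the compact set of 1-Lipschitz functions on $\Omega$ with $Q$-mean zero. For a finitely supported positive measure $\mu$ of mass $M>0$, put

$$
W(\mu)=\max_{g\in\mathcal D_Q}\langle g,\mu\rangle=M\,W_1(\mu/M,Q).
$$

The maximizer, denoted $D_\mu$, is unique. To see this, fix an optimal plan between $\mu$ and $MQ$. Every maximizer $g$ satisfies $g(x)-g(z)=|x-z|$ on the support of this plan. For almost every $z$, therefore, $\nabla g(z)$ is the unit tangent of a shortest path from $z$ to an atom paired with it. All maximizers thus have the same gradient almost everywhere.

By compactness, every maximizing sequence converges uniformly to $D_\mu$. Likewise, $D_\mu$ depends continuously on the atoms of $\mu$ and their masses.

**Lemma 1.** *Let $\mu=\sum_{i=1}^N\delta_{x_i}$, where $n/2\le N\le n$ and $x_1,\dots,x_N\in\Omega$ are arbitrary. Let $y\in\Omega$ and $U=D_{\mu+\delta_y}-D_\mu$. Then*

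$$
\int_\Omega|U|^q\,dx+\sum_{i=1}^N|U(x_i)|^q\le C
\qquad\text{and}\qquad\|U\|_\infty\le C .
$$

*Proof. Step 1: smoothing.* We insert the new atom gradually. Fix $t_0\in(0,1)$ and $0<\varepsilon\le t_0^{1/d}$, and let $t\in[t_0,1]$. Put $x_0=y$, $m_0=t$, $m_i=1$ for $i\ge1$, and $M=N+t$. The density $\rho$ of $MQ$ satisfies $c\le\rho\le C$. For $\psi\in\mathbb R^{N+1}$, define

$$
\ell_i(x)=\bigl(|x-x_i|^2+\varepsilon^2\bigr)^{1/2},\qquad
F(x)=\varepsilon\log\sum_ie^{(\psi_i-\ell_i(x))/\varepsilon},\qquad
\pi_x(i)=e^{(\psi_i-\ell_i(x)-F(x))/\varepsilon}.
$$

On the torus, we use Euclidean distances and let the sum run over all periodic copies of the points. Each copy of $x_i$ carries the same $\psi_i$, and similarly for other vectors indexed by $i$. The series converges with all its derivatives, and $F$ is periodic. In integrals over $\Omega$, the terms belonging to the copies of one point are added together.

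Write $\mathbb E_x$, $\operatorname{Var}_x$ and $\operatorname{Cov}_x$ for moments when the index is drawn from $\pi_x$. The variance of a vector means the sum of the variances of its coordinates. Since $\nabla F=-\mathbb E_x\nabla\ell$, the function $F$ is 1-Lipschitz.

Consider

$$
\mathcal J(\psi)=\sum_im_i\psi_i-\int F\rho\,dx .
$$

This function is unchanged by adding a constant to $\psi$, and it tends to $-\infty$ as $\max\psi-\min\psi\to\infty$. Its Hessian is $-\mathcal E$, where

$$
\mathcal E(v,w)=\varepsilon^{-1}\int\operatorname{Cov}_x(v,w)\,\rho\,dx
$$

is positive definite modulo constants. Hence $\mathcal J$ has a unique maximizer $\psi(t)$ with $\langle F,Q\rangle=0$. By the implicit function theorem, this maximizer is smooth in $t$. The first-order conditions are

$$
\int\pi_x(i)\,\rho\,dx=m_i . \tag{3}
$$

Let $v=d\psi/dt$, so that $\partial_tF(x)=\mathbb E_xv$. Differentiating (3) and the normalization gives

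$$
\mathcal E(v,w)=w_0-M^{-1}\sum_im_iw_i\quad\text{for all }w,
\qquad\quad \sum_im_iv_i=0 . \tag{4}
$$

*Step 2: a Faber–Krahn inequality.* Put $A=t^{-1/d}$ and $|w|_m^2=\sum_im_iw_i^2$. Let $w\ge0$ be nonzero, and suppose that $k=\sum_{i:w_i>0}m_i$ is at most $M/2$. We claim that

$$
|w|_m^2\le CA\,k^{2/d}\,\mathcal E(w,w). \tag{5}
$$

Write $E=\mathcal E(w,w)$ and set

$$
u(x)=\mathbb E_xw,\qquad
\kappa(x)=\varepsilon^{-1}\operatorname{Var}_x(\nabla\ell),\qquad
I=\int u|\nabla u|\,dx,\qquad
T=\int u^2\kappa\,dx .
$$

Because $\nabla u=-\varepsilon^{-1}\operatorname{Cov}_x(w,\nabla\ell)$, the Cauchy–Schwarz inequality gives

$$
I\le C\sqrt{ET}. \tag{6}
$$

A second differentiation of $F$ shows that $\kappa=\Delta F+\mathbb E_x\Delta\ell$, and we have $\Delta\ell_i\le d/\ell_i$. Now integrate $u^2\Delta F$ by parts. On the torus there is no boundary term. On a convex body the outward normal derivative of $F$ is nonpositive, because every $x_i$ lies in $\Omega$. In both cases,

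$$
T\le2I+d\int u^2\,\mathbb E_x[1/\ell]\,dx .
$$

Using $u^2\le2w_i^2+2(w_i-u)^2$ and $\ell_i\ge\varepsilon$, we obtain

$$
\int u^2\,\mathbb E_x[1/\ell]\,dx\le2\sum_iw_i^2\int\frac{\pi_x(i)}{\ell_i(x)}\,dx+CE .
$$

Split the last integral at distance $m_i^{1/d}$ from $x_i$, after unfolding it to $\mathbb R^d$ in the torus case. Use $\pi_x(i)\le1$ on the inner part and (3) on the outer part. The integral is then at most $Cm_i^{1-1/d}\le CAm_i$.

It follows that $T\le2I+CA|w|_m^2+CE$. By (6), this gives $T\le C(A|w|_m^2+E)$, and hence

$$
I\le C\sqrt{AE}\,|w|_m+CE. \tag{7}
$$

Next we bound $|w|_m$ in terms of $I$. By (3),

$$
|w|_m^2=\int u^2\rho\,dx+\varepsilon E,\qquad
\int u\rho\,dx=\sum_im_iw_i\le\sqrt k\,|w|_m .
$$

Let $b=3|w|_m/(4\sqrt k)$ and $g=(u^2-b^2)_+$. Since $u^2\le g+bu$,

$$
\tfrac14|w|_m^2\le\int g\rho\,dx+\varepsilon E .
$$

By Markov's inequality, the set $\{g>0\}$ has $\rho$-mass at most $4k/3\le2M/3$. Thus $g$ vanishes on a fixed fraction of $\Omega$. The Sobolev–Poincaré inequality, which is invariant under dilation, gives $\|g\|_{d/(d-1)}\le C\|\nabla g\|_1\le CI$. Hölder's inequality then yields

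$$
|w|_m^2\le Ck^{1/d}I+4\varepsilon E .
$$

Combining this with (7), we find $|w|_m^2\le C(Ak^{2/d}+k^{1/d}+\varepsilon)E$. Finally, $k\ge t$ implies $\varepsilon\le k^{1/d}\le Ak^{2/d}$. This proves (5).

*Step 3: level sets.* Let $a$ be a median of $v$ for the weights $m_i$. For $s>0$, let $k(s)$ be the mass of $\{i:v_i-a>s\}$, and put

$$
w=\min\{(v-a-s)_+,\,s\}.
$$

Both $w$ and $v-w$ are nondecreasing functions of $v$, so $\operatorname{Cov}_x(v-w,w)\ge0$. By (4), $\mathcal E(w,w)\le\mathcal E(v,w)\le s$. Inequality (5) therefore gives

$$
s\,k(2s)\le CA\,k(s)^{2/d}.
$$

Let $p=d/(d-2)$ and $Y=\sup_{s>0}s^pk(s)$, which is finite. Since $p-1=2p/d$, the last display implies $Y\le CAY^{2/d}$, that is, $Y\le CA^p$. The same argument applies to $-v$. Consequently,

$$
\sum_{i:|v_i-a|>s}m_i\le C(A/s)^p .
$$

Every mass is at least $t$, so $\max_i|v_i-a|\le CAt^{-1/p}=Ct^{-1+1/d}$. Integrate the tail bound up to this maximum, using $q>p$ and $A\le t^{-1+1/d}$. This bounds the $L^q(m)$ norm of $v-a$ by $Ct^{-1+1/d}$.

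As $v$ has mean zero, its norm is at most twice that of $v-a$. Jensen's inequality and (3) now give

$$
\|\partial_tF\|_q+\Bigl(\sum_im_i|v_i|^q\Bigr)^{1/q}\le Ct^{-1+1/d}. \tag{8}
$$

The right-hand side is integrable on $(0,1]$.

*Step 4: removing the smoothing.* Fix $t$ and put $\mu_t=\mu+t\delta_y$. As $\varepsilon\to0$,

$$
F(x)=\max_i\{\psi_i-|x-x_i|\}+o(1)
$$

uniformly in $\psi$ and $x$. The choice $\psi_i=D_{\mu_t}(x_i)$ therefore shows that $\max\mathcal J\ge W(\mu_t)-o(1)$.

At the normalized maximizer we have $F\in\mathcal D_Q$ and $F(x_i)\ge\psi_i-\varepsilon$. Hence

$$
\max\mathcal J=\sum_im_i\psi_i\le\langle F,\mu_t\rangle+M\varepsilon\le W(\mu_t)+M\varepsilon .
$$

It follows that $F\to D_{\mu_t}$ uniformly and that $\psi_i\to D_{\mu_t}(x_i)$.

Integrate (8) over $[t_0,1]$, let $\varepsilon\to0$, and then let $t_0\to0$. This proves the first assertion. The second follows because $U$ is 2-Lipschitz and unit balls have volume at least $c$. ∎

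From now on, a *configuration* is a sum of $n-1$ unit atoms. The cost of inserting a further atom at $y$ is

$$
h_\mu(y)=W(\mu+\delta_y)-W(\mu).
$$

This function is 1-Lipschitz in $y$. Optimality of the two discriminators gives $D_\mu(y)\le h_\mu(y)\le D_{\mu+\delta_y}(y)$. By Lemma 1 there is thus a constant $C_0$ such that

$$
D_\mu\le h_\mu\le D_\mu+C_0 . \tag{9}
$$

Lemma 1 does not directly control the dependence of $h_\mu$ on $\mu$, because each $y$ involves a different transport problem. The next lemma provides a substitute.

**Lemma 2.** *There is a $K$, depending only on $d$, with the following property. For every $\eta\in[n^{-1/3},1]$ there is a function $\tilde h_\mu(y)$, continuous in $y$ and the atoms of $\mu$, such that $|\tilde h_\mu-h_\mu|\le C\eta$ and*

$$
\|\tilde h_\mu-\tilde h_{\mu'}\|_{L^r(P)}\le C\eta^{-K}n^{-1/r},\qquad r\in\{q,2\},
$$

*whenever $\mu$ and $\mu'$ differ in the position of one atom.*

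*Proof. Step 1: localization.* Fix $\mu$ and $y$. Put $D=D_\mu$, $U=D_{\mu+\delta_y}-D$ and $\zeta=\mu-(n-1)Q$. Then

$$
h_\mu(y)=D(y)+U(y)+\langle U,\zeta\rangle ,
$$

and $D$ maximizes $\langle g,\zeta\rangle$ over all 1-Lipschitz functions $g$.

Let $O$ be the connected component of $\{U>\eta\}$ containing $y$, with $O=\emptyset$ if $U(y)\le\eta$. Put $u=(U-\eta)1_O$.

If two 1-Lipschitz functions agree on the relative boundary of $O$, then using one on $O$ and the other elsewhere gives a 1-Lipschitz function. This is seen by following a shortest path. In particular, $D+u$ and $D+U-u$ are 1-Lipschitz. Optimality of $D$ gives $\langle U-u,\zeta\rangle\le0$, and so

$$
h_\mu(y)\le D(y)+u(y)+\langle u,\zeta\rangle+\eta. \tag{10}
$$

By Lemma 1, $0\le u\le C$, and both $\mu(O)$ and the volume of $O$ are at most $C\eta^{-2}$.

Suppose that $O$ contains a point at distance $L$ from $y$. Being connected, it contains points at all distances $0,\eta,2\eta,\dots$ up to $L$. The balls of radius $\eta/4$ about these points are disjoint, and $U\ge\eta/2$ on them. Lemma 1 gives $L\eta^{d+q-1}\le C$. We can therefore fix $R=C\eta^{-d-1}$ so that $B(y,R-1)$ contains $y$ and the closure of $O$.

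*Step 2: comparison of two configurations.* Define

$$
\operatorname{dist}_y(\mu,\mu')=\int_{B(y,R)}|D_\mu-D_{\mu'}|\,dx+\sup_g\langle g,\mu-\mu'\rangle ,
$$

where $g$ ranges over the 1-Lipschitz functions with $|g(x)|\le(R-|x-y|)_+$. This is a pseudometric on configurations, and it is continuous in $(\mu,\mu',y)$.

Let $\mu'$ be any configuration. Put $D'=D_{\mu'}$ and

$$
\tau=\sup_{B(y,R-1)}|D-D'|,\qquad u'=(D+u-\tau-D')_+1_O .
$$

On $O$ we have $D'+u'=\max\{D',D+u-\tau\}$, and this maximum equals $D'$ on the relative boundary of $O$. Hence $D'+u'$ is 1-Lipschitz. Also $u-2\tau\le u'\le u$.

Use $D'+u'-\langle u',Q\rangle$ as a competitor in $W(\mu'+\delta_y)$. This gives

$$
h_{\mu'}(y)\ge D'(y)+u'(y)+\langle u',\zeta\rangle+\langle u',\mu'-\mu\rangle-\langle u',Q\rangle. \tag{11}
$$

The last term has absolute value at most $C\eta^{-2}/n\le C\eta$. Moreover, $u'/C$ is admissible in the supremum defining $\operatorname{dist}_y$. Subtracting (11) from (10), we obtain

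$$
h_\mu(y)-h_{\mu'}(y)\le C\eta+C\eta^{-2}\tau+C\operatorname{dist}_y(\mu,\mu').
$$

Averaging the 2-Lipschitz function $|D-D'|$ over balls of radius $\eta^3$ shows that $\tau\le2\eta^3+C\eta^{-3d}\operatorname{dist}_y(\mu,\mu')$. Consequently, for all $\mu$ and $\mu'$,

$$
h_\mu(y)-h_{\mu'}(y)\le C\eta+L_\eta\operatorname{dist}_y(\mu,\mu'),
\qquad L_\eta=C\eta^{-3d-2}. \tag{12}
$$

*Step 3: the approximation.* Set

$$
\tilde h_\mu(y)=\min_{\nu}\{h_\nu(y)+L_\eta\operatorname{dist}_y(\mu,\nu)\},
$$

where $\nu$ ranges over the compact set of configurations. This function is continuous, and (12) gives $h_\mu-C\eta\le\tilde h_\mu\le h_\mu$. By the triangle inequality,

$$
|\tilde h_\mu(y)-\tilde h_{\mu'}(y)|\le L_\eta\operatorname{dist}_y(\mu,\mu').
$$

Suppose now that $\mu'$ is obtained from $\mu$ by moving one atom from $x$ to $x'$. Apply Lemma 1 twice to the $n-2$ common atoms. This gives $\|D_\mu-D_{\mu'}\|_r\le C$ for $r\in\{q,2\}$.

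The supremum in $\operatorname{dist}_y(\mu,\mu')$ is at most $R\,1_{B(x,R)}(y)+R\,1_{B(x',R)}(y)$. Together with Young's inequality, this shows that $y\mapsto\operatorname{dist}_y(\mu,\mu')$ has $L^r(dy)$ norm at most $CR^{d+1}$. Since the density of $P$ is at most $C/n$, the lemma follows with $K=3d+2+(d+1)^2$. ∎

## Appendix B: Proofs of Theorems 1 and 3

We use two standard inequalities. The first is the Efron–Stein inequality (Efron and Stein, 1981; Steele, 1986). For a square integrable function $Y$ of independent variables,

$$
\operatorname{Var}Y\le\tfrac12\sum_i\mathbb E(Y-Y^{(i)})^2,
$$

where $Y^{(i)}$ is obtained by resampling the $i$th variable.

The second is due to Heyde and Brown (1970); see also Haeusler (1988). Let $\xi_1,\dots,\xi_n$ be martingale differences with finite fourth moments. Let $V$ be the sum of their conditional variances, and let $\sigma^2=\mathbb EV>0$. Then

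$$
\sup_x\Bigl|\mathbb P\Bigl[\sum_k\xi_k\le\sigma x\Bigr]-\Phi(x)\Bigr|
\le C\Bigl(\frac{\sum_k\mathbb E\xi_k^4+\operatorname{Var}V}{\sigma^4}\Bigr)^{1/5}. \tag{13}
$$

*Proof of Theorem 1.* In the dilated space, let $S=W(\sum_{i=1}^n\delta_{X_i})$ and $\sigma^2=\operatorname{Var}S$. Thus $S$ is $n^{1+1/d}$ times the original statistic. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(P)$.

Let $\mu=\sum_{i=1}^{n-1}\delta_{X_i}$. For $1\le k\le n$, define

$$
H_k(y)=\mathbb E\bigl[\,h_\mu(y)-\langle h_\mu,P\rangle\ \big|\ X_1,\dots,X_{k-1}\bigr].
$$

Given $X_1,\dots,X_{k-1}$, the configuration $\sum_{i\ne k}\delta_{X_i}$ has the same law as $\mu$ and is independent of $X_k$. The martingale differences of $S$ are therefore $\xi_k=H_k(X_k)$, with conditional variances $\|H_k\|^2$. Hence

$$
\sigma^2=\sum_{k=1}^n\mathbb E\|H_k\|^2,\qquad |H_k|\le Cn^{1/d}, \tag{14}
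$$

where the second bound holds because $h_\mu$ is 1-Lipschitz. The sequence $(H_k)$ is itself a martingale in $L^2(P)$.

Define $\tilde H_k$ in the same way from $\tilde h_\mu$. By Lemma 2, $|\tilde H_k-H_k|\le C\eta$, and changing one observation changes $\tilde H_k$ by at most $C\eta^{-K}n^{-1/r}$ in $L^r(P)$. Orthogonality of martingale increments gives

$$
\bigl(\mathbb E\|H_n-H_k\|^2\bigr)^{1/2}\le C\eta+C\eta^{-K}\sqrt{(n-k)/n}. \tag{15}
$$

*Part (a).* We first show that $\mathbb E\|H_n\|^2\ge c$. Let $L=C_0+4$. Choose an integer $K_1$, independent of $n$, that exceeds the $nQ$-mass of every ball of radius $L+1$.

Suppose that $B(z,1)$ contains at least $K_1$ atoms of $\mu$. An optimal plan must then move mass from one of these atoms, say $x$, to a point outside $B(z,L+1)$. Along the corresponding shortest path, $D_\mu$ decreases at unit speed. Let $x'$ be the point at distance $L$ from $x$ on this path. By (9),

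$$
h_\mu(x)-h_\mu(x')\ge L-C_0=4.
$$

So $|H_n|\ge2$ at one of these two points. As $H_n$ is 1-Lipschitz,

$$
\int_{B(z,L+2)}H_n^2\,dP\ge c/n .
$$

The space $\Omega$ contains at least $cn$ disjoint balls of radius $L+2$. For each of them, the central unit ball contains at least $K_1$ atoms with probability at least $c$. Summing over the balls proves that $\mathbb E\|H_n\|^2\ge c$.

Now take $\eta$ in (15) to be a sufficiently small constant. It follows that, for some constant $c_1>0$, we have $\mathbb E\|H_k\|^2\ge c$ whenever $n-k\le c_1n$. By (14),

$$
\sigma^2\ge cn. \tag{16}
$$

The martingale property and (15) with $\eta=1$ also give

$$
n\|H_1\|^2\le\sigma^2\le n\,\mathbb E\|H_n\|^2\le n(\|H_1\|^2+C).
$$

By (9) and Lemma 1, $h_\mu$ is uniformly within $C$ of the optimal discriminator for all $n$ observations. Hence $\|H_1\|$ differs by at most $C$ from $n^{1/d}\operatorname{Var}[\bar D_n(X)]^{1/2}$, where $\bar D_n$ is in the original units. Together with (16), this proves (a).

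*Concentration of the conditional covariances.* Let $Q'\in\mathcal P$ be a second distribution, possibly equal to $Q$, and mark the corresponding objects with a prime. Put

$$
\Lambda_k=1+\mathbb E\|H_k\|^2+\mathbb E\|H'_k\|^2.
$$

The exponent conjugate to $q=7/4$ is $7/3$. By (14),

$$
\|\tilde H_k\|_{L^{7/3}(P)}^2\le\|\tilde H_k\|^{12/7}\|\tilde H_k\|_\infty^{2/7}\le Cn^{2/(7d)}(1+\|H_k\|^2).
$$

Apply the Efron–Stein inequality to $(\tilde H_k,\tilde H'_k)$. Bound each difference by Hölder's inequality, placing the change of one factor in $L^q(P)$ and the other factor in $L^{7/3}(P)$. This gives

$$
\operatorname{Var}\bigl[(\tilde H_k,\tilde H'_k)\bigr]
\le Cn\cdot\eta^{-2K}n^{-8/7}\cdot n^{2/(7d)}\Lambda_k
\le C\eta^{-2K}n^{-3/35}\Lambda_k .
$$

We also have

$$
\bigl|(H_k,H'_k)-(\tilde H_k,\tilde H'_k)\bigr|\le C\eta\,(1+\|H_k\|+\|H'_k\|).
$$

Choose $\eta=n^{-b}$ with $b=3/(70(K+1))$. Then $\operatorname{Var}[(H_k,H'_k)]\le Cn^{-2b}\Lambda_k$. By the Cauchy–Schwarz inequality, (14) and (16),

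$$
\operatorname{Var}\Bigl[\sum_{k=1}^n(H_k,H'_k)\Bigr]
\le Cn^{1-2b}(n+\sigma^2+\sigma'^2)\le Cn^{-2b}\sigma^2\sigma'^2. \tag{17}
$$

*Part (b).* By (14) and (16),

$$
\sum_k\mathbb E\xi_k^4\le Cn^{2/d}\sigma^2\le Cn^{2/d-1}\sigma^4.
$$

Insert this bound and (17), with $Q'=Q$, into (13). The result follows with $\beta=2b/5$.

*Part (c).* Let $P,Q_1,\dots,Q_J$ vary with $n$. By compactness, it suffices to consider a subsequence along which the correlation matrices converge to some $\Sigma$.

Fix $a\in\mathbb R^J$. The martingale differences $\sum_ja_j\xi_k^{(j)}/\sigma^{(j)}$ are uniformly $O(n^{1/d-1/2})$. By (17), the sum of their conditional variances converges in probability to $a^\top\Sigma a$. These two properties imply that their sum converges in distribution to $N(0,a^\top\Sigma a)$ (Hall and Heyde, 1980, Corollary 3.1).

The standardized vector therefore converges to $N(0,\Sigma)$, as does its Gaussian counterpart. The limit has continuous marginals, so the probabilities of orthants converge uniformly. ∎

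*Proof of Theorem 3.* We return to the original units. Part (b) is Theorem 1(b) with $Q=Q_\gamma$.

All $\gamma\in\Gamma_0$ have $Q_\gamma=P$. They therefore share the same statistic and the same critical value, and the event in (a) is

$$
\{W_1(P_n,P)\le e_n(P,P)+z_{1-\alpha}s_n(P,P)\}.
$$

So (a) also follows from Theorem 1(b).

For (c), use the triangle inequality together with two bounds. First, $e_n(Q,Q)\le Cn^{-1/d}$ for every distribution $Q$ on $\mathcal X$ when $d\ge3$ (Fournier and Guillin, 2015, Theorem 1). Second, $s_n(Q,Q)\le Cn^{-1/2}$ by Theorem 1(a). ∎

## Appendix C: Proof of Theorem 2

Here $\Omega$ is the torus of volume $n$, and $P=Q$ is uniform. By Theorem 1, it suffices to show that $\sigma^2/n$ has a finite limit. We keep the notation of Appendix B.

*Step 1: moment bounds.* By translation invariance, $\mathbb ED_\mu(x)$ is constant in $x$. Its integral is zero, so it vanishes. Apply the Efron–Stein inequality at each $x$ and integrate over $\Omega$. Lemma 1 gives $\mathbb E\|D_\mu\|_2^2\le Cn$.

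Let $\chi_R$ be the uniform density on $B(0,R)$. For fixed $R$ and large $n$, Young's inequality gives $\|g*\chi_R\|_2\le CR^{-d/14}\|g\|_q$. We can thus apply the same argument to $D_\mu*\chi_R$. By stationarity,

$$
\mathbb E[D_\mu(0)^2]\le C,\qquad \mathbb E[(D_\mu*\chi_R)(0)^2]\le CR^{-d/7}. \tag{18}
$$

Since $|D_\mu(0)-(D_\mu*\chi_R)(0)|\le R$, the variables $D_\mu(0)^2$ are uniformly integrable in $n$. By (9), so are the variables $h_\mu(0)^2$.

*Step 2: the limit of the discriminator.* The optimal plan between $\mu$ and $(n-1)Q$ is unique. Indeed, its direction is determined almost everywhere by $\nabla D_\mu$, and almost no point is collinear with two distinct periodic copies of the atoms. Lift $\mu$, $D_\mu$ and this plan periodically to $\mathbb R^d$, using shortest paths to lift the plan.

Let $\square=[0,1)^d$. The expected transport cost per unit volume is $\mathbb E\int_\square D_\mu\,d\mu$. This is at most $C$, by (18), the Lipschitz property and the Cauchy–Schwarz inequality. The expected mass transported farther than $L$ from or into $\square$ is therefore at most $C/L$.

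The lifted triples are tight, for the vague topology on measures and locally uniform convergence of functions. Every subsequential limit $(\Pi,F,\pi)$ is stationary and has the following properties:

- $\Pi$ is a Poisson process of unit intensity.
- $F$ is 1-Lipschitz and satisfies the bounds (18).
- $\pi$ has marginals $\Pi$ and Lebesgue measure, by the bound $C/L$ above.
- $F(x)-F(z)=|x-z|$ for $\pi$-almost every $(x,z)$.

Take two subsequential limit laws, possibly the same one. Realize them as $(\Pi,F,\pi)$ and $(\Pi,F',\pi')$, conditionally independent given $\Pi$. The resulting collection is jointly stationary.

Split $\mathbb R^d$ into integer translates of $\square$ and use stationarity. This gives

$$
\mathbb E\int_{\square\times\mathbb R^d}\{F'(x)-F'(z)\}\,d\pi
=\mathbb E\int_\square F'\,d\Pi-\mathbb E\int_\square F'\,dz=:\mathcal V(F').
$$

All terms are integrable by (18). The same identity holds with $F$ in place of $F'$.

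Since $F'(x)-F'(z)\le|x-z|=F(x)-F(z)$ on the support of $\pi$, we get $\mathcal V(F')\le\mathcal V(F)$. By symmetry, equality holds. Hence $F'(x)-F'(z)=|x-z|$ for $\pi$-almost every pair.

As in Appendix A, this forces $\nabla F=\nabla F'$ almost everywhere. The difference $F-F'$ is thus constant in space, and the second bound in (18) shows that the constant is zero.

Two conditionally independent variables that are almost surely equal are functions of the conditioning variable. We conclude that $F=F(\Pi)$, with the same function for every subsequence. So $(\mu,D_\mu)$ converges in distribution to $(\Pi,F(\Pi))$.

*Step 3: the limit of the insertion cost.* For a locally finite measure $\nu$ and a 1-Lipschitz function $g$ on $\mathbb R^d$, let

$$
\Psi_R(\nu,g)=\sup_u\Bigl\{g(0)+u(0)+\int u\,d\nu-\int u\,dx\Bigr\}.
$$

Here $u$ ranges over the nonnegative functions that vanish outside $B(0,R)$ and for which $g+u$ is 1-Lipschitz.

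The functional $\Psi_R$ is continuous. Indeed, the admissible $u$ are 2-Lipschitz with a common bounded support. Moreover, if $g$ changes by at most $\tau$ on the ball, the construction of $u'$ in Lemma 2 gives an admissible function within $2\tau$ of $u$.

Fix $\eta$, and let $R$ be at least the radius chosen in Lemma 2. For large $n$, the competitor argument in (11) and the bound (10) give

$$
\Psi_R(\mu,D_\mu)\le h_\mu(0)\le\Psi_R(\mu,D_\mu)+C\eta .
$$

The functionals $\Psi_R$ increase with $R$. It follows that $(\mu,h_\mu(0))$ converges in distribution to $(\Pi,\mathsf h(\Pi))$, where

$$
\mathsf h(\Pi)=\lim_{R\to\infty}\Psi_R(\Pi,F(\Pi)).
$$

*Step 4: the limit of the variance.* Lemma 2 and the Efron–Stein inequality give

$$
\operatorname{Var}\langle h_\mu,P\rangle\le C\eta^2+C\eta^{-2K}n^{-1/7}.
$$

This variance therefore tends to zero. Let $\mu'$ share its first $k-1$ points with $\mu$, its other points being drawn independently. By translation invariance,

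$$
\mathbb E\|H_k\|^2=\operatorname{Cov}\bigl(h_\mu(0),h_{\mu'}(0)\bigr)+o(1)
$$

uniformly in $k$. These quantities are bounded by Step 1.

Suppose that $k/n\to t\in(0,1)$. Then $(\mu,\mu')$ converges in distribution to a pair $(\Pi,\Pi_t)$ of unit Poisson processes that share a Poisson process of intensity $t$ and are otherwise independent. By Step 3, every joint subsequential limit of the two insertion costs equals $(\mathsf h(\Pi),\mathsf h(\Pi_t))$. Uniform integrability gives convergence of the covariances. By (14) and dominated convergence,

$$
\frac{\sigma^2}{n}\ \longrightarrow\ \sigma_d^2:=\int_0^1\operatorname{Cov}\bigl(\mathsf h(\Pi),\mathsf h(\Pi_t)\bigr)\,dt<\infty .
$$

The limit is positive by (16). Since $\sigma^2/n=n^{1+2/d}s_n^2(P,P)$, Theorem 1(b) completes the proof. ∎
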